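\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\A{{\mathbf A}}\def\D{{\mathbf D}}\def\G{{\mathbf G}}\def\I{{\mathbf I}}
\def\K{{\mathbf K}}\def\L{{\mathbf L}}\def\M{{\mathbf M}}\def\N{{\mathbf N}}
\def\U{{\mathbf U}}\def\W{{\mathbf W}}\def\X{{\mathbf X}}\def\Z{{\mathbf Z}}
\def\a{{\mathbf a}}\def\b{{\mathbf b}}\def\g{{\mathbf g}}\def\s{{\mathbf s}}
\def\u{{\mathbf u}}\def\v{{\mathbf v}}\def\w{{\mathbf w}}\def\x{{\mathbf x}}
\def\y{{\mathbf y}}\def\z{{\mathbf z}}
\def\ph{{\bm\phi}}\def\ps{{\bm\psi}}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\E{{\mathbb E}}
\def\DPP{\mathrm{DPP}}\def\nnz{\mathrm{nnz}}\def\tv{d_{\mathrm{tv}}}
\def\Oracle{\textsc{Oracle}}\def\Observe{\textsc{Observe}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
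\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Sampling Determinantal Point Processes\\ as Fast as Solving Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Determinantal point processes (DPPs) are a basic model of random subsets. When the sample contains a constant fraction of the $n$ items, known samplers take matrix multiplication time, even for a well-conditioned kernel. We show that a sample within total variation distance $\epsilon$ of a DPP with kernel $\L$ can be obtained from $\mathrm{polylog}(n/\epsilon)$ linear systems, each in a matrix of the form $\L$ plus a diagonal.

As a result, we sample in time $\tilde O(\sqrt{\kappa_\ell}\cdot n^2)$ for any $\ell=O(n^{0.729})$, where $\kappa_\ell$ is the condition number of $\L$ with the eigenvalues above the $\ell$th removed. Sparse well-conditioned kernels can be sampled in nearly input-sparsity time. Random spanning trees can be sampled with nearly linear work and polylogarithmic depth.

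The analysis couples the DPP with a stream of almost uniform observations. We generate each observation by a Markov chain that uses only ridge regression solves and mixes in logarithmically many steps.
\end{abstract}

\section{Introduction}

Random subsets with negative correlations appear throughout machine learning, numerical linear algebra and probability. The standard model is the determinantal point process \cite{HKPV06,KT12}. Given an $n\times n$ positive semidefinite kernel $\L$, the distribution $\DPP(\L)$ picks $S\subseteq[n]$ with probability proportional to $\det(\L_{S,S})$. DPPs and their fixed-size limits describe diverse data summaries, volume sampling for regression, free fermions, and random spanning trees.

Their main drawback is the cost of sampling. The classical algorithms diagonalize or factor the kernel, which takes $O(n^3)$ time, or about $n^\omega$ with fast matrix multiplication. Later methods replace $n$ by the sample size $k$ in most of this cost and reach $\tilde O(nk^{\omega-1})$ \cite{ALV22}. This gives no saving when $k=\Theta(n)$, which is the case for every kernel whose eigenvalues are of constant order. For such a kernel, a linear system takes only $\tilde O(n^2)$ time. The same gap appears for graphs. Laplacian systems can be solved with nearly linear work and polylogarithmic depth \cite{PS14}, but the samplers for spanning trees that we know of achieve only one of the two. This raises a basic question:
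\begin{quote}
\emph{Can a DPP be sampled in the time needed to solve linear systems in its kernel?}
\end{quote}

The work of Derezi\'nski, LeJeune, Needell and Rebrova \cite{DLNR24} uses DPPs to build linear solvers. It exploits the fact that a DPP, on average, acts as the ridge filter $\A^\top\A(\A^\top\A+\lambda\I)^{-1}$. Since a DPP is too expensive to draw, they couple it with a stream of uniform samples that contains it. The outcome is a solver whose running time ignores the top of the spectrum.

In this paper, we use linear solvers to sample DPPs, and answer the question positively. We couple the DPP with an almost uniform stream from which it can be read off. The law of that stream depends on the DPP only through ridge filters. We show how to generate the stream by applying these filters to a few vectors, which the solver of \cite{DLNR24} does quickly.

\subsection{Main results}

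Let $\L$ have eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. Suppose that we are given a lower bound $0<\lambda\leq\lambda_n$, and write $\kappa_\ell=\lambda_\ell/\lambda$. For $\lambda=\lambda_n$, this is the spectral tail condition number of \cite{DLNR24}. In the statements about $\L$, the notation $\tilde O$ hides polylogarithmic factors in $n$, $1/\epsilon$ and $\kappa_1$.

\begin{thm}\label{t:dense}
Given a positive definite $n\times n$ matrix $\L$, we can sample a set whose law is within total variation distance $\epsilon$ of $\DPP(\L)$ in time
\[
\tilde O\big(\sqrt{\kappa_\ell}\cdot n^2\big)\quad\text{for any}\quad \ell=O\big(n^{\frac1{\omega-1}}\big).
\]
More generally, time $\tilde O(\sqrt{\kappa_{\ell+1}}\cdot n^2+\ell^\omega)$ suffices for every $\ell<n$.
\end{thm}

There is no restriction on the sample size. For a kernel that is well-conditioned apart from $n^{0.729}$ large eigenvalues, the running time is nearly linear in the size of the input. To our knowledge, no bound below $n^\omega$ was previously known even when $\I\preceq\L\preceq2\I$.

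\smallskip\noindent
\textbf{A general reduction.}
Theorem \ref{t:dense} is a consequence of a reduction that makes no assumption on the spectrum. Its formal version is Theorem \ref{t:main}.

\begin{thm}\label{t:informal}
For any positive semidefinite $\L$, sampling from $\DPP(\L)$ to error $\epsilon$ reduces to $O(\log^8(n/\epsilon))$ linear systems in matrices $\L+\W^{-1}$, where $\W$ is a positive diagonal matrix. The entries of $\W$ and $\W^{-1}$ are at most $\mathrm{poly}(n/\epsilon)$, and the systems need only be solved to accuracy $1/\mathrm{poly}(n/\epsilon)$. The remaining work is $O(n\log^8(n/\epsilon))$.
\end{thm}

Any structure that helps a linear solver for these matrices therefore helps the sampler. Sparsity is one example.

\begin{cor}\label{c:sparse}
Given a positive definite $\L$, we can sample from $\DPP(\L)$ to error $\epsilon$ in time $\tilde O(\sqrt{\kappa_1}\cdot\nnz(\L))$.
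\end{cor}

\noindent
\textbf{Limits of matrix-vector access.}
Corollary \ref{c:sparse} touches $\L$ only through products $\v\mapsto\L\v$. No sampler of this type can ignore the top eigenvalues, so the use of a stochastic solver in Theorem \ref{t:dense} is essential.

\begin{thm}\label{t:lower}
Let $4\leq\ell\leq n/2$. Consider an algorithm that accesses $\L$ only through adaptive matrix-vector products, and samples from $\DPP(\L)$ to error $1/10$ for every positive definite $\L$ with $\lambda_{\ell+1}=\lambda_n$. It must use more than $\ell/2$ products in the worst case.
\end{thm}

\paragraph{Application: Spanning trees in parallel.}
The reduction also covers volume sampling, where the linear systems become weighted least squares problems. For a graph, these are Laplacian systems.

\begin{cor}\label{c:trees}
Consider a connected graph with $m$ edges, whose positive edge weights differ by a factor of at most $R$. A spanning tree with probability proportional to the product of its weights can be sampled to error $\epsilon$ with work $m\cdot\mathrm{polylog}(mR/\epsilon)$ and depth $\mathrm{polylog}(mR/\epsilon)$.
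\end{cor}

\subsection{Main technical contributions}

Most DPP samplers decide on one item at a time, using its probability conditioned on the earlier decisions. Each such probability is a quadratic form in an inverse matrix, so this amounts to $n$ linear systems. Random probing estimates all $n$ probabilities from a few systems, but only to low accuracy in each coordinate. Our algorithm does not estimate these probabilities at all.

\smallskip\noindent
\textbf{Technical contribution 1:} \emph{Coupling with an almost uniform stream.}
Let $S$ be a hidden DPP sample. We observe a vector $\u\in[-1,1]^n$ whose coordinates are uniform outside of $S$, and have density $(1+\eta x)/2$ on $S$, where $\eta=1/\mathrm{polylog}(n/\epsilon)$. Polylogarithmically many observations reveal $S$. Given the past, the next observation has density
\[
p_\K(\u)=2^{-n}\det(\I+\eta\U\K),\qquad \U=\mathrm{diag}(\u),
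\]
where $\K$ is the ridge filter of a reweighted kernel (Lemma \ref{l:stream}). Since $\|\K\|\leq1$, this is the determinant of a matrix close to the identity, however ill-conditioned $\L$ may be. This step is an instance of stochastic localization, with a bounded observation chosen to suit the next step.

\smallskip\noindent
\textbf{Technical contribution 2:} \emph{Fast mixing via Gaussian auxiliary fields.}
A determinant in the numerator of a density is not a Gaussian integral, but one in the denominator is. Following the multiboson method from lattice field theory \cite{Lus94,BdF95}, we use
\[
\text{(Lemma \ref{l:boson})}\qquad \det(\I+\eta\U\K)\ \approx\ \prod_{j}\big|\det(\I+\eta\zeta_j\U\K)\big|^{-2},
\]
for logarithmically many roots of unity $\zeta_j$. This gives a joint law for $\u$ and a few Gaussian vectors. Given $\u$, the vectors can be drawn using products with $\K$. Given the vectors, the $n$ coordinates of $\u$ are independent.

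Our main technical result is that alternating between these two steps is a Euclidean contraction with high probability (Lemma \ref{l:mixing}). The proof needs only $\|\K\|\leq1$, with no locality or sparsity. It is important here that $\u$ is continuous. Changing one coordinate of $\u$ perturbs the other conditional laws by an amount that is small in $\ell_2$ but can be large in $\ell_1$. A continuous coupling pays only the $\ell_2$ norm.

\smallskip\noindent
\textbf{From solves to running times.}
We show that the sampler tolerates inexact products with $\K$ (Section \ref{s:inexact}). We then observe that adding a nonnegative diagonal to $\L$ does not increase any $\kappa_\ell$, once the system is suitably rescaled (Lemma \ref{l:scaling}). Thus all of the systems that arise are as easy as $\L$ itself.

\section{Related work}

\noindent\textbf{Sampling DPPs.}
The spectral sampler is due to \cite{HKPV06}, and samplers based on triangular factorization are developed in \cite{Pou20}. Intermediate sampling \cite{DCV19} and domain sparsification \cite{ALV22} are efficient when the sample is small. Markov chains with local moves mix rapidly \cite{AOR16}, and their steps can be implemented with iterative solvers \cite{LSJ16}. However, they need at least as many steps as there are items in the sample. For large samples, the best bound we know of is the cost of matrix multiplication. The smallest exponent that we have seen in use is $\omega\leq2.25$ (see, e.g., \cite{SZ26}). Our $\tilde O(n^2)$ bound for well-conditioned kernels uses no fast matrix multiplication.

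\smallskip\noindent\textbf{Spanning trees and parallel sampling.}
Schild \cite{Sch18} sampled spanning trees in almost linear time using Laplacian solvers, and \cite{ALOVV21} obtained nearly linear time with a sequential Markov chain. Polylogarithmic depth with polynomial work is known for spanning trees \cite{AHSS21} and for DPPs \cite{AHL23,ACV24}.

The last two papers are the closest to ours. They simulate stochastic localization \cite{Eld13,CE22,EM22}, and our outer loop follows the same plan. Their algorithms evaluate all marginals of the reweighted distribution, that is, the diagonal of a matrix inverse. We replace this computation by a few linear solves.

\smallskip\noindent\textbf{Fermion simulation.}
L\"uscher \cite{Lus94} proposed to approximate a determinant by a product of inverse determinants, and to represent those by Gaussian fields. Bori\c{c}i and de Forcrand \cite{BdF95} gave the non-Hermitian version that we use. The representation in Lemma \ref{l:boson} is theirs. What we add is its combination with weak observations, and the resulting mixing guarantee.

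\smallskip\noindent\textbf{Linear systems with outlying eigenvalues.}
Fast solvers for matrices with a few large eigenvalues were obtained through DPP couplings in \cite{DY24,DLNR24}, and through recursive preconditioning in \cite{DS26}. We use them as black boxes.

\section{Preliminaries}

\textbf{Notation.}
We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\tv$ for total variation distance. Sampling \emph{to error $\epsilon$} means that the law of the output is within $\tv$ distance $\epsilon$ of the target. For vectors $\u,\w,\z$, the matrices $\U,\W,\Z$ are the corresponding diagonal matrices. A standard complex Gaussian vector has density $\pi^{-n}e^{-\|\g\|^2}$ on $\C^n$. We count operations on real numbers, with unit cost for elementary functions and for drawing a uniform or Gaussian variable.

\smallskip\noindent\textbf{Determinantal model.}
Let $\mu$ be a distribution on subsets of $[n]$. For $\w\in\R_{>0}^n$, its reweighting is $\mu_\w(S)\propto\mu(S)\prod_{i\in S}w_i$.

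\begin{dfn}\label{d:admissible}
We call $\mu$ \emph{admissible} if for every $\w\in\R^n_{>0}$ there is a real matrix $\K_\w$ with $\|\K_\w\|\leq1$ such that
\begin{equation}\label{eq:gen}
\E_{S\sim\mu_\w}\prod_{i\in S}(1+z_i)=\det(\I+\Z\K_\w)\qquad\text{for all }\z\in\R^n.
\end{equation}
\end{dfn}

\begin{lem}\label{l:examples}
The following distributions are admissible.
\begin{enumerate}
\item $\DPP(\L)$ for positive semidefinite $\L$, with $\K_\w=\I-(\I+\W^{1/2}\L\W^{1/2})^{-1}$.
\item Volume sampling, $\mu(S)\propto\det(\A_{S,:})^2$ over $|S|=d$, for $\A\in\R^{n\times d}$ of rank $d$. Here $\K_\w$ is the orthogonal projection onto the column span of $\W^{1/2}\A$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first case, $\mu_\w=\DPP(\N)$ for $\N=\W^{1/2}\L\W^{1/2}$. Expanding in principal minors, the left side of \eqref{eq:gen} equals $\det(\I+(\I+\Z)\N)/\det(\I+\N)=\det(\I+\Z\N(\I+\N)^{-1})$. In the second case, let $\tilde\A=\W^{1/2}\A$. By the Cauchy--Binet formula, the left side equals $\det(\tilde\A^\top(\I+\Z)\tilde\A)/\det(\tilde\A^\top\tilde\A)=\det(\I+\Z\K_\w)$. In both cases $\mathbf 0\preceq\K_\w\preceq\I$.
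\end{proof}

When $\L=\A\A^\top/\lambda$ and $\w=\mathbf 1$, the first kernel is $\A(\A^\top\A+\lambda\I)^{-1}\A^\top$. Multiplying a vector by it is one ridge regression solve. We access $\mu$ only through such products.

\begin{dfn}
A \emph{$\xi$-accurate oracle} takes $\w\in\R^n_{>0}$ and $\v\in\R^n$, and returns a vector $\Oracle(\w,\v)$ within distance $\xi\|\v\|$ of $\K_\w\v$. It may fail with probability $\xi$, using fresh randomness in each call. We apply it to a complex vector by treating the real and imaginary parts separately.
\end{dfn}

\noindent\textbf{One-dimensional laws.}
Let $\nu(a,b)$ be the distribution on $[-1,1]$ with density proportional to $e^{-ax-bx^2}$. The \emph{oscillation} of a function is its supremum minus its infimum.

\begin{lem}\label{l:onedim}
If the log-ratio of two probability densities has oscillation at most $\theta$, then their total variation distance is at most $\theta$. In particular, for $\theta=2|a-a'|+|b-b'|$ we have $\tv(\nu(a,b),\nu(a',b'))\leq\theta$. If in addition $|a|,|b|\leq1/4$, then the quantile functions of these two laws differ by at most $5\theta$ at every point.
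\end{lem}
\begin{proof}
The ratio of the densities is at least $1$ somewhere, so it is at least $e^{-\theta}$ everywhere. Hence the distance is at most $1-e^{-\theta}\leq\theta$. For the last claim, the two distribution functions differ by at most $\theta$, and the density of $\nu(a,b)$ is at least $e^{-3/4}/2\geq1/5$.
\end{proof}

\section{Main Algorithm and Sampling Guarantee}

Given $n$ and $\epsilon\in(0,1)$, we fix the parameters
\begin{equation}\label{eq:params}
\Lambda=\max\big\{20,\lceil\ln(8n/\epsilon)\rceil\big\},\qquad
\eta=\frac1{128\Lambda^2},\qquad T=\frac{72\Lambda}{\eta^2},\qquad \xi=e^{-4\Lambda},
\end{equation}
and the roots of unity $\zeta_j=\exp(2\pi\mathrm ij/(2\Lambda+1))$. Note that $n\leq e^\Lambda$. We have not optimized the constants or the powers of $\Lambda$.

A \emph{family of fields} is a collection of vectors $\ph_j,\ps_j\in\C^n$ for $j\in[\Lambda]$. Its \emph{coefficients} $\a,\b\in\R^n$ are
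\begin{equation}\label{eq:coeff}
a_i=2\eta\sum_{j=1}^\Lambda\mathrm{Re}\big(\zeta_j\overline{\phi_{ji}}\,\psi_{ji}\big),\qquad
b_i=\eta^2\sum_{j=1}^\Lambda|\psi_{ji}|^2 .
\end{equation}

\begin{algorithm}[ht]
\caption{DPP sampling from weak observations}\label{alg:outer}
\begin{algorithmic}[1]
\State $\w\gets\mathbf 1$, $\s\gets\mathbf 0$
\For{$t=1,\dots,T$}
\State $\u\gets\Observe(\w)$\label{line:observe}
\State $\s\gets\s+\u$, and $w_i\gets w_i(1+\eta u_i)$ for all $i$
\State \textbf{if} $\max_i|\ln w_i|>108\Lambda$ \textbf{then return} $\emptyset$
\EndFor
\State \Return $\{i: s_i>\eta T/6\}$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Observe(\w)$}\label{alg:inner}
\begin{algorithmic}[1]
\State $\u\gets\mathbf 0$
\For{$\Lambda$ sweeps}
\For{$j=1,\dots,\Lambda$}
\State Draw a standard complex Gaussian $\g_j$, and set $\ph_j\gets\mathbf 0$
\State Repeat $\Lambda$ times: $\ph_j\gets\g_j-\eta\zeta_j\U\cdot\Oracle(\w,\ph_j)$\label{line:iterate}
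\State $\ps_j\gets\Oracle(\w,\ph_j)$
\EndFor
\State Compute $\a,\b$ from \eqref{eq:coeff}
\State For each $i$ independently, draw $u_i\sim\nu(a_i,b_i)$ by rejection sampling\label{line:reject}
\EndFor
\State \Return $\u$
\end{algorithmic}
\end{algorithm}

In line \ref{line:reject} of Algorithm \ref{alg:inner}, we propose a uniform $x\in[-1,1]$ and accept it with probability $\exp(-a_ix-b_ix^2-|a_i|)$. If $32\Lambda$ proposals are rejected, we set $u_i=0$.

\begin{thm}\label{t:main}
Let $\mu$ be admissible, and suppose that we have a $\xi$-accurate oracle for it. Then Algorithm \ref{alg:outer} samples from $\mu$ to error $\epsilon$. It makes $O(\Lambda^8)$ oracle calls, all with weights satisfying $|\ln w_i|\leq108\Lambda$. Apart from these calls, it has work $O(n\Lambda^8)$ and depth $\mathrm{poly}(\Lambda)$.
\end{thm}

\begin{remark}
Symmetry of $\K_\w$ is never used. The theorem therefore also applies to nonsymmetric DPPs with $\L+\L^\top\succeq\mathbf 0$. The computation in Lemma \ref{l:examples} is unchanged, and $\|\K_\w\|\leq1$ follows from $\|\N\x\|\leq\|(\I+\N)\x\|$.
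\end{remark}

The next three sections analyze the outer loop, the Markov chain, and the effect of inexact solves.

\section{Reduction to Weak Observations via Coupling}

For a real matrix $\K$ with $\|\K\|\leq1$, define
\[
p_\K(\u)=2^{-n}\det(\I+\eta\U\K),\qquad\u\in[-1,1]^n.
\]
The determinant is positive because $\|\eta\U\K\|<1$. It is affine in each $u_i$, so its average over the cube is its value at $\u=\mathbf 0$. Hence $p_\K$ is a probability density.

\begin{lem}\label{l:stream}
Suppose that line \ref{line:observe} of Algorithm \ref{alg:outer} is replaced by an exact draw from $p_{\K_\w}$. Then the algorithm samples from $\mu$ to error $2ne^{-\Lambda}$.
\end{lem}
\begin{proof}
Draw $S\sim\mu$. Given $S$, draw independent vectors $\u^{(1)},\dots,\u^{(T)}\in[-1,1]^n$, each with density $2^{-n}\prod_{i\in S}(1+\eta u_i)$. Let $w^{(t)}_i=\prod_{r\leq t}(1+\eta u_i^{(r)})$.

By Bayes' rule, the law of $S$ given the first $t$ vectors is $\mu_{\w^{(t)}}$. By \eqref{eq:gen}, the conditional density of the next vector is therefore
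\[
\E_{S\sim\mu_{\w^{(t)}}}\Big[2^{-n}\prod_{i\in S}(1+\eta u_i)\Big]=p_{\K_{\w^{(t)}}}(\u).
\]
So this stream has the same law as the one generated by the modified algorithm. It remains to show that the algorithm recovers $S$ from it.

Given $S$, the variables $u_i^{(t)}$ are independent. Their mean is $\eta/3$ if $i\in S$, and $0$ otherwise. By the maximal form of Hoeffding's inequality and a union bound, with probability at least $1-2n\exp(-\eta^2T/72)=1-2ne^{-\Lambda}$ we have
\[
\Big|\sum_{r\leq t}\Big(u^{(r)}_i-\E\big[u_i^{(r)}\mid S\big]\Big)\Big|<\frac{\eta T}6\qquad\text{for all }i\in[n],\ t\leq T.
\]
On this event, the final value of $s_i$ exceeds $\eta T/6$ exactly when $i\in S$. Also, every partial sum has absolute value at most $\eta T/2$. Since $|\ln(1+x)-x|\leq x^2$ for $|x|\leq1/2$, we get $|\ln w_i^{(t)}|\leq\frac32\eta^2T=108\Lambda$. Thus the algorithm does not stop early, and it returns $S$.
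\end{proof}

\section{Sampling an Observation via Gaussian Auxiliary Fields}

In this section, $\K$ is any real matrix with $\|\K\|\leq1$. For $\u\in[-1,1]^n$, let
\[
\M_j(\u)=\I+\eta\zeta_j\U\K,\qquad\text{so that}\qquad\|\M_j(\u)^{-1}\|\leq2 .
\]
Given $\u$, an \emph{exact sweep} draws independent standard complex Gaussians $\g_1,\dots,\g_\Lambda$ and forms the fields
\begin{equation}\label{eq:fields}
\ph_j=\M_j(\u)^{-1}\g_j,\qquad\ps_j=\K\ph_j .
\end{equation}
It then replaces $\u$ by a draw from $\prod_i\nu(a_i,b_i)$, where $\a,\b$ are the coefficients \eqref{eq:coeff}. Our goal is the following bound.

\begin{lem}\label{l:mixing}
Starting from $\u=\mathbf 0$, the law of $\u$ after $\Lambda$ exact sweeps is within total variation distance $(4\Lambda^2+2)e^{-3\Lambda}$ of $p_\K$.
\end{lem}

We first identify a stationary distribution, using the representation of \cite{Lus94,BdF95}.

\begin{lem}\label{l:boson}
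Let $q(\u)\propto\prod_{j=1}^\Lambda|\det\M_j(\u)|^{-2}$ be a probability density on $[-1,1]^n$. Then $q$ is preserved by an exact sweep, and $\tv(q,p_\K)\leq e^{-3\Lambda}$.
\end{lem}
\begin{proof}
Consider the density on $[-1,1]^n\times(\C^n)^\Lambda$ proportional to
\[
\exp\Big(-\sum_{j=1}^\Lambda\|\M_j(\u)\ph_j\|^2\Big).
\]
Since $\int_{\C^n}e^{-\|\M\ph\|^2}d\ph=\pi^n|\det\M|^{-2}$, the marginal of $\u$ is $q$. Given $\u$, the vectors $\ph_j$ are distributed as in \eqref{eq:fields}. Given these vectors, and writing $\ps_j=\K\ph_j$, we have
\[
\sum_j\|\M_j(\u)\ph_j\|^2=\sum_{i,j}\big|\phi_{ji}+\eta\zeta_ju_i\psi_{ji}\big|^2
=\sum_j\|\ph_j\|^2+\sum_i\big(a_iu_i+b_iu_i^2\big).
\]
So the conditional law of $\u$ is $\prod_i\nu(a_i,b_i)$. An exact sweep is thus a two-block Gibbs update, and it preserves $q$.

Next, let $\X=\eta\U\K$ and $r=2\Lambda+1$. As $r$ is odd, we have $\prod_{j=0}^{r-1}(1+\zeta_jx)=1+x^r$. As $\X$ is real, $\det(\I+\zeta_{r-j}\X)$ is the complex conjugate of $\det(\I+\zeta_j\X)$. Therefore,
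\[
\det(\I+\X)\prod_{j=1}^\Lambda|\det\M_j(\u)|^2=\det(\I+\X^r).
\]
The eigenvalues of $\X^r$ have modulus at most $\eta^r$, so $|\ln\det(\I+\X^r)|\leq2n\eta^r$. Hence $\ln(p_\K/q)$ has oscillation at most $4n\eta^r\leq e^{-3\Lambda}$, and Lemma \ref{l:onedim} applies.
\end{proof}

The contraction relies on the fields having small entries. Let $B=4\sqrt\Lambda$, so that
\begin{equation}\label{eq:B}
\eta\Lambda B^2=1/8 .
\end{equation}
We call a family of fields \emph{$\beta$-bounded} if all entries of all of its vectors have modulus at most $\beta$.

\begin{lem}\label{l:fields}
The following hold.
\begin{enumerate}
\item For each fixed $\u$, the family \eqref{eq:fields} is $B$-bounded with probability at least $1-2\Lambda e^{-3\Lambda}$.
\item A $B$-bounded family has $|a_i|\leq1/4$ and $0\leq b_i\leq\eta/8$. A $2B$-bounded family has $|a_i|\leq1$ and $0\leq b_i\leq\eta/2$.
\item Suppose that two $2B$-bounded families satisfy $\|\ph_j-\ph_j'\|\leq\Delta$ and $\|\ps_j-\ps_j'\|\leq\Delta$ for all $j$. Then the vector $\bm\theta$ with entries $\theta_i=2|a_i-a_i'|+|b_i-b_i'|$ satisfies $\|\bm\theta\|\leq3\Delta/B$.
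\end{enumerate}
\end{lem}
\begin{proof}
Each of the $2n\Lambda$ entries in \eqref{eq:fields} is a circular complex Gaussian with variance at most $4$. Its modulus exceeds $B$ with probability at most $e^{-B^2/4}=e^{-4\Lambda}$, which gives the first claim. The second claim follows from \eqref{eq:coeff} and \eqref{eq:B}.

For the third claim, write $\overline\phi\psi-\overline{\phi'}\psi'=(\overline\phi-\overline{\phi'})\psi+\overline{\phi'}(\psi-\psi')$ in each coordinate, and treat $|\psi|^2-|\psi'|^2$ in the same way. Bounding the undifferenced factors by $2B$ gives
\[
\|\a-\a'\|\leq2\eta\Lambda\cdot4B\Delta=\frac\Delta B,\qquad
\|\b-\b'\|\leq\eta^2\Lambda\cdot4B\Delta=\frac{\eta\Delta}{2B}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mixing}]
Run two copies of the chain, one from $\u=\mathbf 0$ and one from $\u'\sim q$. In each sweep, both copies use the same vectors $\g_j$. In the first $\Lambda-1$ sweeps, we draw the $i$th coordinates of the two copies by applying their quantile functions to a common uniform variable. In the last sweep, we use a maximal coupling of the two product laws. Each copy on its own is a correct run of the chain.

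The vectors $\g_j$ of a sweep are independent of the current states. So, by Lemma \ref{l:fields}(1), all $2\Lambda$ families of fields that occur are $B$-bounded, except with probability $4\Lambda^2e^{-3\Lambda}$. Suppose that this holds, and consider one sweep with current states $\u,\u'$. From $\M_j(\u)\ph_j=\g_j=\M_j(\u')\ph_j'$ we get
\[
\ph_j-\ph_j'=\M_j(\u)^{-1}\big(\M_j(\u')-\M_j(\u)\big)\ph_j'=\eta\zeta_j\,\M_j(\u)^{-1}(\U'-\U)\,\ps_j' .
\]
The entries of $\ps_j'$ have modulus at most $B$, so $\|(\U'-\U)\ps_j'\|\leq B\|\u-\u'\|$. Since $\|\K\|\leq1$, it follows that
\[
\|\ps_j-\ps_j'\|\leq\|\ph_j-\ph_j'\|\leq2\eta B\,\|\u-\u'\| .
\]
Lemma \ref{l:fields}(3) now gives $\|\bm\theta\|\leq6\eta\|\u-\u'\|$.

In each of the first $\Lambda-1$ sweeps, Lemmas \ref{l:fields}(2) and \ref{l:onedim} show that the new states are within distance
\[
5\|\bm\theta\|\leq30\eta\,\|\u-\u'\|\leq e^{-7}\|\u-\u'\|,
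\]
where we used $\eta\leq1/51200$. Before the last sweep, we therefore have $\|\u-\u'\|\leq2\sqrt n\,e^{-7(\Lambda-1)}$. By Lemma \ref{l:onedim}, the two product laws in the last sweep are at total variation distance at most
\[
\sum_i\theta_i\leq\sqrt n\,\|\bm\theta\|\leq2n\,e^{-7(\Lambda-1)}\leq e^{-3\Lambda}.
\]
Thus the two copies end in different states with probability at most $(4\Lambda^2+1)e^{-3\Lambda}$. By Lemma \ref{l:boson}, the second copy has law $q$, which is within $e^{-3\Lambda}$ of $p_\K$.
\end{proof}

\section{Error Analysis with Inexact Solves}\label{s:inexact}

Algorithm \ref{alg:inner} differs from the exact chain in three ways. It truncates the iteration for $\M_j(\u)^{-1}\g_j$, it uses an inexact oracle, and it limits the number of rejection trials. None of these matters.

\begin{lem}\label{l:inexact}
The output of $\Observe(\w)$ is within total variation distance $9\Lambda^2e^{-3\Lambda}$ of $p_{\K_\w}$.
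\end{lem}
\begin{proof}
Let $\K=\K_\w$. We compare one sweep of Algorithm \ref{alg:inner} with one exact sweep, using the same state $\u$ and the same vectors $\g_j$. Let $\ph_j,\ps_j$ be the exact fields, and $\hat\ph_j,\hat\ps_j$ the computed ones. Except with probability $2\Lambda e^{-3\Lambda}+2\Lambda(\Lambda+1)\xi$, the exact family is $B$-bounded and all oracle calls succeed. Assume that this is the case.

Fix $j$. By induction, the iterates in line \ref{line:iterate} have norm at most $2\|\g_j\|$. The exact field satisfies $\ph_j=\g_j-\eta\zeta_j\U\K\ph_j$. So the error $\delta_t$ after $t$ iterations obeys
\[
\delta_{t+1}\leq\eta\delta_t+2\eta\xi\|\g_j\|,\qquad\delta_0\leq2\|\g_j\| .
\]
As $2\eta^\Lambda\leq\xi$, we obtain $\|\hat\ph_j-\ph_j\|\leq2\xi\|\g_j\|$, and then $\|\hat\ps_j-\ps_j\|\leq4\xi\|\g_j\|$. Moreover, $\|\g_j\|=\|\M_j(\u)\ph_j\|\leq2\sqrt nB$. Both errors are thus at most $\Delta=8\xi\sqrt nB\leq B$, and the computed family is $2B$-bounded.

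By Lemmas \ref{l:fields}(3) and \ref{l:onedim}, the product laws defined by the two families are within distance $\sqrt n\cdot3\Delta/B=24n\xi$. By Lemma \ref{l:fields}(2), each rejection trial accepts with probability at least $e^{-2-\eta/2}\geq1/8$. So the probability that some coordinate runs out of trials is at most $n(7/8)^{32\Lambda}\leq n\xi$.

In total, the two sweeps can be coupled to agree except with probability
\[
2\Lambda e^{-3\Lambda}+2\Lambda(\Lambda+1)\xi+25n\xi\leq4\Lambda e^{-3\Lambda}.
\]
Summing over the $\Lambda$ sweeps and adding the bound of Lemma \ref{l:mixing} gives $(8\Lambda^2+2)e^{-3\Lambda}\leq9\Lambda^2e^{-3\Lambda}$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{t:main}]
Couple Algorithm \ref{alg:outer} with its exact version from Lemma \ref{l:stream}, one observation at a time. By Lemma \ref{l:inexact}, the two runs differ with probability at most
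\[
T\cdot9\Lambda^2e^{-3\Lambda}\leq1.1\cdot10^7\,\Lambda^7e^{-3\Lambda}\leq e^{-\Lambda},
\]
where the last step holds for all $\Lambda\geq20$. The total error is at most $(2n+1)e^{-\Lambda}\leq\epsilon$.

There are $T\Lambda=O(\Lambda^6)$ sweeps. Each uses $2\Lambda(\Lambda+1)$ oracle calls and $O(n\Lambda^2)$ further operations, which run in parallel over the coordinates. The range of the weights is enforced by the stopping rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:informal}]
By Lemma \ref{l:examples}, $\K_\w\v=\v-\W^{-1/2}(\L+\W^{-1})^{-1}\W^{-1/2}\v$. Suppose that we solve the system in $\L+\W^{-1}$ with residual at most $\xi e^{-108\Lambda}$ relative to its right-hand side. Since $\|\W^{-1/2}(\L+\W^{-1})^{-1}\W^{-1/2}\|\leq1$ and $|\ln w_i|\leq108\Lambda$, the error in $\K_\w\v$ is at most $\xi\|\v\|$. The claim follows from Theorem \ref{t:main}.
\end{proof}

The weights can be very uneven, so $\L+\W^{-1}$ can be far worse conditioned than $\L$. A diagonal scaling removes this effect at every position in the spectrum.

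\begin{lem}\label{l:scaling}
Let $\L\succeq\lambda\I$ with $\lambda>0$, and let $\w\in\R^n_{>0}$. Define
\[
\D=(\lambda\I+\W^{-1})^{-1/2},\qquad\hat\L=\D(\L+\W^{-1})\D .
\]
Then $1\leq\lambda_i(\hat\L)\leq\kappa_i$ for all $i$. Moreover, $\K_\w=\I-\G\hat\L^{-1}\G$ for a diagonal matrix $\G$ with $\|\G\|\leq1$.
\end{lem}
\begin{proof}
We have $\hat\L=\I+\D(\L-\lambda\I)\D$ and $\|\D\|^2\leq1/\lambda$. Hence $\hat\L\succeq\I$, and the Courant--Fischer theorem gives $\lambda_i(\hat\L)\leq1+(\lambda_i-\lambda)/\lambda=\kappa_i$. For the second claim, take $\G=\W^{-1/2}\D=(\I+\lambda\W)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense} and Corollary \ref{c:sparse}]
By Lemma \ref{l:scaling}, if $\|\hat\L\x-\G\v\|\leq\xi\|\G\v\|$, then $\v-\G\x$ is within $\xi\|\v\|$ of $\K_\w\v$. The residual can be checked with one product, so $O(\Lambda)$ repetitions reduce a constant failure probability to $\xi$. An oracle call therefore costs $\tilde O(1)$ solves in $\hat\L$.

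We use the following solvers for an $n\times n$ positive definite matrix with eigenvalues $\hat\lambda_1\geq\dots\geq\hat\lambda_n$. Each reaches relative residual $\xi$ in the stated time, up to polylogarithmic factors in $n$, $1/\xi$ and $\hat\lambda_1/\hat\lambda_n$.
\begin{itemize}
\item Accelerated sketch-and-project \cite[Theorem 2]{DLNR24} takes time $n^2(\hat\lambda_\ell/\hat\lambda_n)^{1/2}$ for any $\ell=O(n^{1/(\omega-1)})$.
\item Recursive preconditioning \cite[Section 1.1]{DS26} takes time $n^2(\hat\lambda_{\ell+1}/\hat\lambda_n)^{1/2}+\ell^\omega$ for any $\ell<n$. Their bound is in terms of an averaged ratio, which is at most this one.
\item Conjugate gradient takes $(\hat\lambda_1/\hat\lambda_n)^{1/2}$ matrix-vector products.
\end{itemize}
For $\hat\L$, we have $\hat\lambda_i/\hat\lambda_n\leq\kappa_i$ and $\nnz(\hat\L)\leq\nnz(\L)$. Theorem \ref{t:main} now gives all three running times.
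\end{proof}

\begin{proof}[Proof of Corollary \ref{c:trees}]
Let $\A$ be the signed edge-vertex incidence matrix with one column removed, and with each row scaled by the square root of its edge weight. Then $\det(\A_{S,:})^2$ is the product of the weights in $S$ if $S$ is a spanning tree, and $0$ otherwise. So the target is volume sampling on a ground set of size $n=m$.

Let $\tilde\A=\W^{1/2}\A$. Then $\K_\w\v=\tilde\A\x^*$, where $\tilde\A^\top\tilde\A\x^*=\tilde\A^\top\v$. The matrix $\tilde\A^\top\tilde\A$ is a Laplacian with one row and column removed, and its condition number is $\mathrm{poly}(mR/\epsilon)$. For such a system, the solver of Peng and Spielman \cite{PS14} returns, with at least constant probability, a vector $\x$ such that $\|\tilde\A(\x-\x^*)\|\leq\xi\|\tilde\A\x^*\|$. It has work $m\cdot\mathrm{polylog}(mR/\epsilon)$ and depth $\mathrm{polylog}(mR/\epsilon)$.

We run $O(\Lambda)$ copies and keep the one that minimizes $\|\tilde\A\x-\v\|$, which also minimizes $\|\tilde\A(\x-\x^*)\|$. Since $\|\tilde\A\x^*\|\leq\|\v\|$, returning $\tilde\A\x$ is a $\xi$-accurate oracle. Theorem \ref{t:main} completes the proof.
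\end{proof}

\section{Lower Bound for Samplers with Matrix-vector Access}

We show that the size of a DPP sample can reveal the exact number of large eigenvalues, which is hard to learn from few products. The next lemma is the standard peeling argument for Wishart matrices, as used in \cite{BHSW20}.

\begin{lem}\label{l:wishart}
Let $\G\in\R^{n\times\rho}$ have independent standard Gaussian entries, and let $k<\rho\leq n$. The answers to $k$ adaptive products with $\G\G^\top$ can be simulated, without knowing $\rho$, from independent variables $\chi^2_\rho,\chi^2_{\rho-1},\dots,\chi^2_{\rho-k+1}$.
\end{lem}
\begin{proof}
Let $\v$ be the first query, normalized to unit length. Set $\g=\G^\top\v$ and $\G_\perp=(\I-\v\v^\top)\G$, which are independent. Rotating the columns so that the first one is aligned with $\g$, we can write
\[
\G\G^\top=\y\y^\top+\G'\G'^\top,\qquad\y=\|\g\|\v+\z .
\]
Here $\z$ and the $\rho-1$ columns of $\G'$ are independent standard Gaussian vectors in $\v^\perp$, and they are independent of $\|\g\|^2\sim\chi^2_\rho$. The answer to the query is $\|\g\|\y$, which can be generated from $\|\g\|^2$ and $\z$. Given $\y$, any later query reduces to a product with $\G'\G'^\top$ on $\v^\perp$. The claim follows by induction.
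\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
For $\rho\in\{\ell-1,\ell\}$, take $\G$ as in Lemma \ref{l:wishart}, and let
\[
\L=\tau\I+\tau^{-1}\G\G^\top,\qquad\tau=\frac1{1000n}.
\]
In both cases $\lambda_{\ell+1}=\lambda_n=\tau$. Setting all $z_i$ equal in \eqref{eq:gen} shows that the size of $S\sim\DPP(\L)$ is a sum of independent Bernoulli variables with means $\lambda_i/(1+\lambda_i)$. Averaging over $\G$,
\[
\Pr(|S|\neq\rho)\leq n\tau+\tau\,\E\,\mathrm{tr}\big((\G^\top\G)^{-1}\big)=n\tau+\frac{\tau\rho}{n-\rho-1}\leq0.002 .
\]
So the output laws of the sampler in the two cases are at distance at least $1-2(0.1+0.002)>0.79$.

Now suppose that the sampler makes at most $k\leq\ell/2$ products. For $r\geq3$, the Hellinger affinity of $\chi^2_r$ and $\chi^2_{r-1}$ is
\[
\frac{\Gamma(r/2-1/4)}{\sqrt{\Gamma(r/2)\,\Gamma(r/2-1/2)}}\geq\exp\Big(-\frac1{8(r-1)}\Big),
\]
because $(\ln\Gamma)''(x)\leq2/x$ for $x\geq1$. We apply this with $r=\ell,\dots,\ell-k+1$, all of which satisfy $r-1\geq\ell/2$. The two sequences of variables in Lemma \ref{l:wishart} then have affinity at least $e^{-1/8}$. Their total variation distance is at most $(1-e^{-1/4})^{1/2}<0.48$. By Lemma \ref{l:wishart}, the same bound holds for the output laws, which is a contradiction.
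\end{proof}

\section{Conclusions}

We showed that sampling a determinantal point process requires only polylogarithmically many linear solves. Progress on linear systems with low-rank, sparse or Laplacian structure therefore carries over to sampling. This gives nearly linear time samplers for well-conditioned kernels, for dense kernels with large outlying eigenvalues, and for spanning trees in parallel.

The result has limits. The sampler is approximate, although the dependence on $1/\epsilon$ is polylogarithmic. Our constants are too large for direct use in practice. For a kernel with an ill-conditioned tail, the reduction still holds, but it is only as fast as the available solver. Finally, conditioning a general DPP on its size does not preserve Definition \ref{d:admissible}, and we leave that case open.

\end{document}
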